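\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\pa{\partial}
\def\les{\lesssim}
\def\ka{\kappa}
\def\a{\alpha}
\def\b{\beta}
\def\om{\omega}
\def\la{\lambda}
\def\R{\mathbb{R}}
\def\e{\mathrm{e}}
\def\tr{\operatorname{tr}}
\def\cI{\mathcal{I}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cR{\mathcal{R}}
\def\fg{\mathfrak{g}}
\def\fe{\mathfrak{e}}
\def\bH{\mathbf{H}}
\def\bV{\mathbf{V}}
\def\bA{\mathbf{A}}
\def\Lie{\mathcal{L}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the inspiral of a binary system in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth asymptotically flat solutions of the Einstein equations in which two bodies orbit each other and spiral inward by emitting gravitational waves. The bodies are two solitons of a cubic Klein-Gordon field. For all sufficiently small values of the coupling constant $\ka$, the solutions exist on the radiation reaction time scale, which contains at least of the order of $\ka^{-5/2}$ revolutions. On this time scale the semi-major axis and the eccentricity of the orbit obey the equations of Peters and Mathews, and the emitted wave is given by Einstein's quadrupole formula. The initial eccentricity is arbitrary, and the orbit is followed while its size decreases from a negative power of $\ka$ to $\log^2\ka$ soliton radii.
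\end{abstract}

\section{Introduction}
The geodesic hypothesis describes the motion of a body whose own gravitational field can be ignored. The best known prediction of general relativity beyond this approximation is that two bodies in orbit around each other lose energy and angular momentum to gravitational waves, so that the orbit shrinks and becomes circular. The rates were computed by Peters and Mathews \cite{PM}, \cite{Peters}, and the decay of the orbit was later observed in the binary pulsar \cite{TFM}. This computation and its refinements \cite{Damour}, \cite{Blanchet} rest on formal expansions. The need for a derivation within the exact theory was stressed by Ehlers, Rosenblum, Goldberg and Havas \cite{ERGH}. The purpose of this paper is to prove that the Einstein equations have solutions which behave as predicted for the whole duration of the inspiral.

As in the works of Stuart \cite{Stuart} and Yang \cite{Yang} on the geodesic hypothesis, the bodies are solitons of a nonlinear Klein-Gordon field. We consider the Einstein-scalar field system
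\begin{equation}\label{EKG}
\begin{cases}
R_{\a\b}-\frac12 R(g)\, g_{\a\b}=8\pi\ka\, T_{\a\b},\\
\Box_g\phi-V'(\phi)=0,
\end{cases}
\qquad V(\phi)=\frac12\phi^2-\frac14\phi^4,
\end{equation}
for a real function $\phi$, where
\[
T_{\a\b}=\pa_\a\phi\,\pa_\b\phi-g_{\a\b}\Big(\frac12\pa^\mu\phi\,\pa_\mu\phi+V(\phi)\Big).
\]
The speed of light is $1$, and Newton's constant $\ka$ is the small parameter. In Minkowski space $(\R^{1+3},\eta)$ the scalar equation has the static solution $Q(x)$, the positive radial decaying solution of $-\Delta Q+Q-Q^3=0$. It represents a body with radius of order one and mass
\[
M=\int_{\R^3}\frac12|\nabla Q|^2+V(Q)\,dx=\frac13\int_{\R^3}|\nabla Q|^2dx .
\]

We place two such bodies at the points $\pm z(t)$ of the plane $x^3=0$. The Newtonian energy, angular momentum and quadrupole moment of the pair are
\[
E=M|\dot z|^2-\frac{\ka M^2}{2|z|},\qquad J=2M(z^1\dot z^2-z^2\dot z^1),\qquad I^{ij}=2Mz^iz^j .
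\]
When $E<0$, the semi-major axis $a(t)$ and the eccentricity $e(t)$ of the relative orbit are defined by
\begin{equation}\label{elements}
E=-\frac{\ka M^2}{2a},\qquad J^2=\frac12\ka M^3a(1-e^2).
\end{equation}
They are constant in Newtonian gravity. The Peters-Mathews equations for two equal masses are
\begin{equation}\label{Peters}
\frac{d\bar a}{dt}=-\frac{128}{5}\,\frac{(\ka M)^3\big(1+\frac{73}{24}\bar e^2+\frac{37}{96}\bar e^4\big)}{\bar a^3(1-\bar e^2)^{7/2}},\qquad
\frac{d\bar e}{dt}=-\frac{608}{15}\,\frac{(\ka M)^3\,\bar e\,\big(1+\frac{121}{304}\bar e^2\big)}{\bar a^4(1-\bar e^2)^{5/2}} .
\end{equation}
Along every solution $\bar e$ is nonincreasing, and $\bar a$ decreases to zero in finite time.

Write $r=|x|$ and $h^{\a\b}=\eta^{\a\b}-\sqrt{-\det g}\,g^{\a\b}$. Our main result is the following.

\begin{thm}\label{main}
Let $e_0\in[0,1)$. There exist $b>0$ and $\ka_*>0$ with the following property. Assume
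\[
0<\ka<\ka_*,\qquad 2\log^2\ka\le R\le\ka^{-b}.
\]
Let $(\bar a,\bar e)$ solve \eqref{Peters} with initial value $(R,e_0)$, and let $T$ be the time at which $\bar a=\log^2\ka$. Then \eqref{EKG} has a smooth solution $([0,T]\times\R^3,g,\phi)$ in harmonic coordinates, and there is a smooth plane curve $z(t)$, such that:
\begin{itemize}
\item[(1)] The spacetime is asymptotically flat, in the sense that
\[
\|g-\eta\|_{L^6(\R^3)}+\|\pa g\|_{H^{10}(\R^3)}\le\ka^{0.99},\qquad\forall t\in[0,T];
\]
\item[(2)] The matter consists of two solitons centered at $\pm z(t)$:
\[
\|\phi-Q(\cdot-z(t))-Q(\cdot+z(t))\|_{H^{10}(\R^3)}\le\ka^{0.99},\qquad\forall t\in[0,T];
\]
\item[(3)] The orbit obeys the Peters-Mathews law:
\[
\Big|\frac{a(t)}{\bar a(t)}-1\Big|+|e(t)-\bar e(t)|\le\ka^{1/30},\qquad\forall t\in[0,T];
\]
\item[(4)] The radiation is given by the quadrupole formula: for $\ka^{-3/5}\le\rho\le T/4$,
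\[
\frac1\rho\int_{2\rho}^T\int_{\rho\le r\le2\rho}\Big|\pa_th^{ij}-\frac{2\ka}{r}\dddot I^{ij}(t-r)\Big|^2dxdt\le\ka^{2.1}.
\]
\end{itemize}
\end{thm}

\begin{remark}
The time $T$ is comparable to $R^4\ka^{-3}$, and the number of revolutions is comparable to $(R/\ka)^{5/2}$. For $e_0=0$ one has $\bar a(t)^4=R^4-\frac{512}{5}(\ka M)^3t$. In (4), the same integral of the quadrupole term alone is comparable to $\ka^2/R$, which is much larger than the error.
\end{remark}
\begin{remark}
If lengths are measured in units of the initial orbit, \eqref{EKG} becomes the system of \cite{Yang} with a cubic nonlinearity, for bodies of size $\epsilon=1/R$ and amplitude $\delta=\sqrt{8\pi\ka}$. The theorem covers $\delta=\epsilon^q$ for all sufficiently large $q$.
\end{remark}
\begin{remark}
The theorem is an existence result for weakly self-gravitating bodies of equal mass. It says nothing about the merger. The soliton $Q$ has one unstable direction, unrelated to gravity, and one parameter in the initial data is tuned so that this direction is not excited. The matter satisfies the null energy condition but not the dominant one. We use this soliton because it is known to have no internal modes, see Theorem \ref{spec}. No unproved spectral hypothesis is needed.
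\end{remark}

We compare Theorem \ref{main} with earlier work. Ehlers and Geroch \cite{EG} derived the geodesic law, and Gralla and Wald \cite{GW} the self-force correction to it, for families of spacetimes whose existence is assumed. Stuart \cite{Stuart} and Yang \cite{Yang} solved the Einstein-scalar field system and showed that a small soliton follows a geodesic of a given vacuum spacetime on a fixed time interval. Hintz \cite{Hintz} constructed vacuum spacetimes with a small Kerr black hole moving along a geodesic in a fixed compact region, and pointed out inspirals along bound orbits as a much harder problem. In these constructions the effect of the radiation on the motion disappears in the limit. The same is true of the results on the Newtonian limit and on post-Newtonian expansions by Rendall \cite{Rendall} and Oliynyk \cite{Oliynyk}, which hold for a bounded number of dynamical times. For charges coupled to the Maxwell field, the radiation reaction term was justified by Kunze and Spohn \cite{KS}. We know of no earlier solution of the Einstein equations in which radiation has been shown to change a bound orbit by an amount comparable to its size.

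The key point of the proof is a separation of two tasks. Partial differential equation estimates are used to show that the solution varies slowly for as long as the orbit stays in a given range. The orbit itself is then determined from two exact conservation laws. In this way we need neither the higher post-Newtonian equations of motion nor any stability property of the orbit.

Section 2 contains notation and estimates in Minkowski space, and Section 3 explains the strategy. In Section 4 we reduce the equations and state the properties of the initial data. Section 5 describes the gravitational field under bootstrap assumptions, and Section 6 contains the energy estimates. In Section 7 we derive the balance laws and prove Theorem \ref{main}. The initial data are constructed in the last section.

\section{Preliminaries and Estimates in Minkowski Space}

\subsection{Conventions}
We fix
\[
\theta=10^{-3},\qquad N=10^8,\qquad \nu=\ka^{\frac12-\theta},\qquad \ell=\ka^{-3/10},\qquad r_*=\ka^{-3/5}.
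\]
The letters $C,c$ denote positive constants depending only on $e_0$. We write $A\les B$, or $A=O(B)$, if $|A|\le CR^CB$. Only finitely many such constants are used. We take $b$ and $\ka_*$ so small that each factor $CR^C$ is at most $\ka^{-\theta/10}$. With this convention
\[
|\log\ka|\les1,\qquad T\les\ka^{-3}.
\]
A term is called \emph{negligible} if it carries a factor $\exp(-c\log^2\ka)$, which is smaller than every power of $\ka$.

We write $\om=x/r$, $\jb r=(1+r^2)^{1/2}$, $\pa=(\pa_t,\nabla)$, and $(\cdot,\cdot)$ for the inner product of $L^2(\R^3)$. The function $\chi$ is a smooth radial cutoff, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and $\chi_\rho=\chi(\cdot/\rho)$. We use the vector fields
\[
Z_0=\nu^{-1}\pa_t,\qquad Z_i=\pa_i .
\]
The symbol $Z^k$ stands for any product of $k$ of them. A norm of $Z^{\le k}u$ is the sum of the norms over all products of length at most $k$. We use $\pa^{\le k}$ and $\nabla^{\le k}$ in the same way.

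\subsection{The soliton}
\begin{thm}\label{spec}
The operator $L=-\Delta+1-3Q^2$ on $L^2(\R^3)$ has spectrum $\{-\la^2\}\cup\{0\}\cup[1,\infty)$ for some $\la>0$. The negative eigenvalue is simple, with a normalized radial eigenfunction $Y$. The kernel is spanned by the $\pa_iQ$. The functions $Q$, $Y$ and all their derivatives are bounded by multiples of $\e^{-r}$. The threshold $1$ is neither an eigenvalue nor a resonance. If $\Pi_c$ is the spectral projection onto $[1,\infty)$, then
\begin{equation}\label{LAP}
\sup_{\zeta\notin\R}\big\|\jb r^{-3}(L-\zeta)^{-1}\Pi_c\jb r^{-3}\big\|_{L^2\to L^2}<\infty .
\end{equation}
\end{thm}
For the nonpositive spectrum see \cite{Weinstein}, \cite{Kwong}. That there is no eigenvalue in $(0,1]$ and no resonance at $1$ was proved for radial functions by Costin, Huang and Schlag \cite{CHS}. Nonradial eigenvalues in $(0,1]$ were excluded by Li and Yang \cite{LY}. A decaying nonradial solution at the threshold is square integrable, so there is no nonradial resonance. The bound \eqref{LAP} then follows from the limiting absorption principle \cite{Agmon} and the threshold analysis of \cite{JK}.

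All curves $z(t)$ in this paper satisfy
\begin{equation}\label{adm}
c\log^2\ka\le|z|\le CR,\qquad|\dot z|\le C\ka^{1/2}.
\end{equation}
We set
\[
Q_\pm=Q(\cdot\mp z),\quad Y_\pm=Y(\cdot\mp z),\quad \Phi=Q_++Q_-,\quad\cV=3Q_+^2+3Q_-^2,\quad L_z=-\Delta+1-\cV,
\]
\[
d(u)=|(u,Y_+)|+|(u,\nabla Q_+)|,\qquad \Xi=\e^{-|x-z|/2}+\e^{-|x+z|/2},\qquad\Upsilon=\min(\jb r,\ka^{-1})^{100}.
\]
The functions $Q_\pm$, $Y_\pm$ and their derivatives, as well as $\Xi$, are $O(\jb r^{-100})$. The product of a function centered at $z$ with one centered at $-z$ is negligible.

By a \emph{weight} we mean a bounded function $\mathsf w>0$ with $\mathsf w(0)\le C$ and $\mathsf w(x)\le C\jb{x-y}^{100}\mathsf w(y)$.

\begin{lem}\label{ell}
For every even function $u$, every weight $\mathsf w$ and every fixed $k\ge0$,
\begin{align}
\|u\|_{H^1}^2&\le C\big((L_zu,u)+C\,d(u)^2\big),\label{coer}\\
\|\mathsf w\nabla^{\le k+2}u\|_{L^2}&\les\|\mathsf w\nabla^{\le k}L_zu\|_{L^2}+|(u,\nabla Q_+)|.\label{ellest}
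\end{align}
\end{lem}
\begin{proof}
Choose cutoffs with $\chi_+^2+\chi_-^2=1$, with $\chi_\pm=1$ on $\{|x\mp z|\le|z|/2\}$, and with first and second derivatives bounded by $C/|z|$. By Theorem \ref{spec}, \eqref{coer} holds for a single center. Apply it to $\chi_\pm u$ and add. The localization errors tend to zero with $\ka$, and by evenness $d(u)$ also controls the modes at $-z$.

Let $\Pi_0$ be the projection onto the kernel of $L$. Then $L+\Pi_0:H^2\to L^2$ is invertible. It remains so after conjugation by $\e^{c\psi}$, for $c$ small and any $\psi$ with $|\nabla\psi|+|\nabla^2\psi|\le1$. The blocks of its inverse between unit cubes therefore decay exponentially with the distance, and the inverse is bounded for every weight. Apply this, translated to $\pm z$, to $\chi_\pm u$, and absorb the localization errors. This gives \eqref{ellest} for $k=0$. The general case follows by local elliptic regularity.
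\end{proof}

Let $G$ be the retarded inverse of $\pa_t^2-\Delta+1$. In the next lemma all functions vanish at early times, and $L^2$ norms are taken over a slab $\{t\le t_1\}$. The treatment of the moving potential is in the spirit of \cite{Beceanu}.

\begin{lem}\label{flatKG}
\textnormal{(a)} We have $\|\Xi\,\pa^{\le1}GF\|_{L^2}\les\|\jb r^{\frac12+\theta}F\|_{L^2}$ and $\|\Xi\,GF\|_{L^2}\les\|F\|_{L^1_tL^2_x}$.

\textnormal{(b)} If $u$ is even and $(\pa_t^2+L_{z(t)})u=F$, then $\|\Xi u\|_{L^2}\les\|\Xi\,GF\|_{L^2}+\|d(u)\|_{L^2_t}$.
\end{lem}
\begin{proof}
(a) The second bound is the Morawetz estimate for the free equation. By Plancherel's theorem in $t$, the first one follows from a uniform bound for
\[
\jb r^{-100}(1,\tau,\nabla)(-\Delta+1-\tau^2)^{-1}\jb r^{-\frac12-\theta},\qquad 0<\operatorname{Im}\tau\le1 .
\]
For $|\tau|\ge2$ this is Agmon's estimate \cite{Agmon}. For $|\tau|\le2$ it holds because the kernel of the resolvent and its gradient are bounded by $C(|x-y|^{-1}+|x-y|^{-2})$.

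(b) The kernel of $G$ is
\[
G(t,x)=\frac{\delta(t-r)}{4\pi r}-\mathbf 1_{t>r}\frac{J_1(\sqrt{t^2-r^2})}{4\pi\sqrt{t^2-r^2}},
\]
where $J_1$ is the Bessel function. So $|G(t,\cdot)|$ gives mass at most $C\jb t^{-3/4}\jb{t-|x|}^{-3/4}$ to the unit ball around $x$. Let $K(t,x)$ be the operator on $L^2(\R^3)$ with kernel $\e^{-|y|/2}G(t,x+y-y')\,3Q^2(y')\e^{|y'|/2}$. Schur's test and the energy estimate give
\begin{equation}\label{Kbd}
\|K(t,x)\|\le C\jb t^{-3/4}\jb{t-|x|}^{-3/4},\qquad\|K(t,x)-K(t,0)\|\le C|x| .
\end{equation}
Put $U(t,y)=\e^{-|y|/2}u(t,y+z(t))$. Since $u=G(\cV u)+GF$ and $u$ is even,
\[
U(t)=\int_{s<t}K(t-s,z(t)-z(s))U(s)\,ds+\int_{s<t}K(t-s,z(t)+z(s))U(s,-\,\cdot)\,ds+U_0(t),
\]
where $\|U_0\|_{L^2}\le\|\Xi\,GF\|_{L^2}$.

By \eqref{adm} and \eqref{Kbd}, the first kernel differs from $K(t-s,0)$ by at most
\[
C\min\big(\ka^{1/2}(t-s),\jb{t-s}^{-3/2}\big).
\]
The second kernel is at most $C(t-s)^{-3/2}$ for $t-s\ge R^2$. For $t-s\le R^2$, the number $|z(t)+z(s)|$ is within $1$ of both $2|z(t)|$ and $2|z(s)|$. Hence the integral of the second kernel in $t$ or in $s$ is at most $C(\inf|z|)^{-1/2}$. By Schur's test in $(t,s)$,
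\[
U=K(\cdot,0)*U+U_1,\qquad\|U_1\|_{L^2}\le\|U_0\|_{L^2}+o(1)\|U\|_{L^2}\quad(\ka\to0).
\]

Let $\tilde u=G(3Q^2\e^{|y|/2}U)$. Then
\[
U=\e^{-|y|/2}\tilde u+U_1,\qquad(\pa_t^2+L)\tilde u=3Q^2\e^{|y|/2}U_1 .
\]
By \eqref{LAP} and Plancherel's theorem, $\|\e^{-|y|/2}\Pi_c\tilde u\|_{L^2}\le C\|U_1\|_{L^2}$. For $\psi=Y$ or $\pa_iQ$ we have $(\tilde u,\psi)=(u,\psi(\cdot-z))-(U_1,\e^{|y|/2}\psi)$. Thus $\|U\|_{L^2}\le C\|U_1\|_{L^2}+C\|d(u)\|_{L^2}$, and the $o(1)$ term is absorbed.
\end{proof}

\subsection{Slowly varying sources and calculus inequalities}
Let $\Box=-\pa_t^2+\Delta$ and let $\Box^{-1}$ be its retarded inverse,
\begin{equation}\label{Kirch}
\Box^{-1}F(t,x)=-\frac1{4\pi}\int\frac{F(t-|x-y|,y)}{|x-y|}\,dy .
\end{equation}
\begin{lem}\label{slow}
Let $F$ vanish for $t\le-5/\nu$. Then
\begin{equation}\label{slow1}
\sup_{t\le1}\|\pa\Box^{-1}F\|_{L^2}\les\sup_{t\le1}\|(|\nabla|+\nu)^{-1}Z_0^{\le1}F\|_{L^2}.
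\end{equation}
If moreover $|Z_0^{\le3}F|\le\jb r^{-10}$ and $\int F\,dx=0$ for all $t$, then
\begin{equation}\label{slow2}
\sup_{t\le1}\|\pa(\Box^{-1}-\Delta^{-1})F\|_{L^2}\les\nu^{3/2},\qquad\sup_{t,x}|(\Box^{-1}-\Delta^{-1})F|\les\nu^2 .
\end{equation}
\end{lem}
\begin{proof}
Use Duhamel's formula in Fourier space. Estimate it directly for $|\xi|\le\nu$, and integrate by parts once in time for $|\xi|\ge\nu$. This gives \eqref{slow1}. The first part of \eqref{slow2} follows, since $(\Box^{-1}-\Delta^{-1})F=\nu^2\Box^{-1}\Delta^{-1}Z_0^2F$ and $|Z_0^{\le3}\hat F|\le C|\xi|$.

The same difference equals $-\frac1{4\pi}\int\Psi(|x-y|,y)dy$, where $\Psi(s,y)=(F(t-s,y)-F(t,y))/s$. We have $\int\Psi(|x|,y)dy=0$ and $|\pa_s\Psi|\le\nu^2\jb y^{-10}$. This gives the second part.
\end{proof}

Let $\cI$ be a time interval of length at least $1/\nu$, and let $\|\cdot\|$ be a mixed Lebesgue norm on $\cI\times\R^3$, possibly with a weight. Then
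\begin{equation}\label{interp}
\|Z^{\le30}u\|\les\ka^{-\theta/2}\|u\|+\ka^{400}\|Z^{\le N-10}u\| .
\end{equation}
To see this, approximate $u$ by its convolution at scale $\ka^{\theta/60}$ in the variables $(\nu t,x)$, using one-sided kernels with $N$ vanishing moments.

We divide $\cI\times\R^3$ into \emph{cells}. A cell is the product of a unit cube with a time interval of length between $1/\nu$ and $2/\nu$. On a cell let $\|u\|_{(k)}=\|Z^{\le k}u\|_{L^2}$, and let $\|u\|_\infty$ be the supremum. The Gagliardo-Nirenberg-Moser inequalities in the variables $(\nu t,x)$ give, for $1\le k\le N$, for smooth $\mathcal F$ and for bounded $u$,
\begin{equation}\label{Moser}
\begin{split}
\|[Z^k,u]w\|_{L^2}&\les\|Zu\|_\infty\|w\|_{(k-1)}+\|w\|_\infty\|Zu\|_{(k-1)},\\
\|uw\|_{(k)}&\les\|u\|_\infty\|w\|_{(k)}+\|w\|_\infty\|Zu\|_{(k-1)},\qquad\|Z\mathcal F(u)\|_{(k-1)}\les\|Zu\|_{(k-1)} .
\end{split}
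\end{equation}
The $L^2$ norm of $u$ does not appear on the right, because one may subtract the mean of $u$ over the cell.

\section{The main idea of the proof}
Ignore powers of $R$ for the moment. The orbital frequency is $\ka^{1/2}$, the binding energy is $\ka$, and the radiated power is $\ka^4$. The solution must therefore be controlled for a time $\ka^{-3}$. An estimate which loses a constant factor on each revolution is of no use.

We measure time derivatives in units of $\nu$, which is slightly larger than the orbital frequency. We then prove that $N$ derivatives $Z$ of the solution are bounded in $L^2$ by $\ka^{-3}$. This is a crude bound, but its exponent does not depend on $N$. By \eqref{interp} it implies that each time derivative of low order gains almost a factor $\nu$. This is a version of the bounded derivative principle of Kreiss \cite{Kreiss}. The choice of $\nu$ removes the orbital dynamics from the top order estimate: Newton's equation bounds $Z_0^{N+2}z$ by $\ka\nu^{-2}Z_0^Nz$, and $\ka\nu^{-2}$ is small.

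For the metric, the top order bound comes from local energy estimates with logarithmic losses, as in \cite{KSS}, \cite{MS}. The scalar field is harder. The attractive $\ka/r$ tail of the metric has bound states of radius $1/\ka$, so local energy cannot be expected to decay. However, such a state has only a fraction $\ka^3$ of its energy near the bodies, and $\ka^3T\les1$. We prove a local energy estimate with a small loss which reflects this, using the absence of internal modes only for $r\ll1/\ka$. The loss is paid for by the smallness of the time derivatives of the coefficients.

Once the solution is known to vary slowly, the deformation of the solitons is given by an elliptic equation. The metric splits into a Schwarzschild part, a retarded integral over the near zone $r\les\ell$, and a small remainder. We then apply Noether's theorem on a ball whose boundary lies in the wave zone. The charges in the ball are, up to small errors, the Newtonian quantities $E$ and $J$. The fluxes are given by the quadrupole formulas. All higher conservative corrections are contained in the errors of the charges, and so they do not accumulate in time. Averaging over the Kepler motion gives \eqref{Peters}. The unstable direction is removed by a shooting argument, as in \cite{CMM}.

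\section{Reduced Einstein Equations}
Let $D=\sqrt{-\det g}$ and $\fg^{\a\b}=Dg^{\a\b}=\eta^{\a\b}-h^{\a\b}$. Indices of $h$ are moved with $\eta$, and $D=1-\frac12\tr h$ up to quadratic terms. In the harmonic gauge
\begin{equation}\label{gauge}
\pa_\a h^{\a\b}=0,
\end{equation}
the system \eqref{EKG} is equivalent to (see for instance \cite{Blanchet})
\begin{align}
&\Box h=S:=-16\pi\ka\cT+\Lambda(h),\qquad\Lambda(h)=h^{\a\b}\pa_\a\pa_\b h+A(h)(\pa h,\pa h),\label{heq}\\
&-\pa_\a(\fg^{\a\b}\pa_\b\phi)+DV'(\phi)=0.\label{phieq}
\end{align}
Here $A(h)$ is a quadratic form depending smoothly on $h$. The tensor $\cT^{\a\b}=D^2T^{\a\b}$ is a smooth function of $(h,\phi,\pa\phi)$ which vanishes to second order in $(\phi,\pa\phi)$. We use the standard local theory for \eqref{heq}, \eqref{phieq}, in the class where $h\in L^6$ is small and all spatial derivatives of $\pa h,\phi,\pa_t\phi$ are in $L^2$. If \eqref{gauge} and its time derivative hold initially, then \eqref{gauge} holds for all time \cite{CB}.

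All fields will be \emph{symmetric}, that is, invariant as tensors under $x\mapsto-x$ and under $x^3\mapsto-x^3$. In particular $\phi,h^{00},h^{ij}$ are even in $x$, and $h^{0i}$ is odd.

\subsection{Decomposition of the scalar field}
As in modulation theory \cite{Weinstein}, \cite{Stuart}, we write
\begin{equation}\label{orth}
\phi=\Phi+v,\qquad(v,\nabla Q_+)=0 .
\end{equation}
For $\phi$ close to a pair of solitons, this determines a smooth plane curve $z(t)$ by the implicit function theorem. Define
\[
P_0=-\pa_\a\fg^{\a\b}\pa_\b,\qquad P_1=P_0+D-\cV=\pa_t^2+L_z+\pa_\a h^{\a\b}\pa_\b+D-1,
\]
where the derivatives act on everything to their right. Equation \eqref{phieq} becomes
\begin{equation}\label{veq}
P_1v=\ddot z\cdot(\nabla Q_+-\nabla Q_-)+F,
\end{equation}
\begin{equation}\label{defF}
\begin{split}
F={}&-\dot z^i\dot z^j\pa_i\pa_j\Phi-\pa_\a(h^{\a\b}\pa_\b\Phi)-(D-1)V'(\Phi)\\
&+3Q_+Q_-\Phi+(3D\Phi^2-\cV)v+D(3\Phi v^2+v^3).
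\end{split}
\end{equation}
The growing and decaying components of $v$, and the quantity used for shooting, are
\[
\a_\pm=(\pa_tv\pm\la v,Y_+),\qquad B(t)=\int_{t-1}^tZ_0^N\a_+(s)\,ds .
\]

\subsection{The Newtonian field}
The energy density and the stress of the static soliton are
\[
\varrho=\tfrac12|\nabla Q|^2+V(Q),\qquad\Sigma^{ij}=\pa_iQ\pa_jQ-\delta_{ij}\varrho .
\]
We have $\pa_j\Sigma^{ij}=0$. Hence $\int\Sigma^{ij}=0$ and $(\pa_iQ,\pa_jQ)=M\delta_{ij}$. Let $\cT_y$ be the tensor with components $\cT_y^{00}=\varrho(\cdot-y)$, $\cT_y^{ij}=\Sigma^{ij}(\cdot-y)$, $\cT_y^{0i}=0$. The leading part $\cT_*$ of $\cT$ has the $00$ and $ij$ components of $\cT_z+\cT_{-z}$, and
\[
\cT_*^{0i}=\dot z^j(\pa_iQ_+\pa_jQ_+-\pa_iQ_-\pa_jQ_-).
\]
It satisfies $\pa_\a\cT_*^{\a0}=0$ and $\pa_j\cT_*^{ij}=0$. The Newtonian field is
\[
h_*=-16\pi\ka\,\Delta^{-1}\cT_* .
\]
For symmetric tensors we write $k\odot k'=k^{\a\b}k'_{\a\b}-\frac12\tr k\tr k'$. Then
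\begin{equation}\label{pairT}
k\odot\cT_z=k^{ij}\pa_iQ_+\pa_jQ_++(\tr k)V(Q_+).
\end{equation}

\begin{lem}\label{Newpot}
The interaction energy $\mathcal U(y-y')=\frac12\int(-16\pi\ka\Delta^{-1}\cT_{y'})\odot\cT_y\,dx$ is a smooth radial function. For $|y|\ge1$, the difference $\mathcal U(y)-\ka M^2/|y|$ and its derivatives decay exponentially.
\end{lem}
\begin{proof}
Since $\Sigma$ is rotation invariant and divergence free, $\hat\Sigma^{ij}=\frac12(\delta_{ij}-\xi_i\xi_j|\xi|^{-2})\hat\Sigma^{kk}$. Hence $\hat\cT_0\odot\hat\cT_0=\frac12\hat\varrho(\hat\varrho+2\hat\Sigma^{kk})$, and
\[
\mathcal U=\ka|\cdot|^{-1}*\varrho*(\varrho+2\Sigma^{kk}).
\]
This is the Newtonian potential of a radial, exponentially decaying density of total mass $\ka M^2$.
\end{proof}

\subsection{Initial data}
The inequalities \eqref{interp} and \eqref{Moser} need a time interval of length $1/\nu$. We therefore supply the initial data together with an approximate past. The following proposition is proved in Section \ref{secdata}.

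\begin{prop}\label{data}
There is a continuous family, indexed by $\sigma\in[\sigma_-,\sigma_+]$, of smooth symmetric fields $(h,\phi)$ on $[-3/\nu,0]\times\R^3$, in the class described above, with the following properties.
\begin{itemize}
\item[(i)] Equations \eqref{gauge}, \eqref{heq}, \eqref{phieq} hold up to errors $\fe_0,\fe_1,\fe_2$ which vanish for $t\ge-2$. They satisfy
\[
\sup_t\|Z^{\le100}\fe_j\|_{L^2}\les\ka^{1000},\quad\|Z^{\le N}\fe_1\|_{L^1L^2}\les1,\quad\|Z^{\le N}\fe_2\|_{L^1L^2\cap L^2L^2}\les\ka^{-1}.
\]
\item[(ii)] We have $|a(0)-R|+|e(0)-e_0|\les\ka$ and $J(0)>0$. The bounds
\begin{equation}\label{databd}
|Z_0^k\ddot z|+\|\Upsilon Z^kv\|_{L^2}\les\ka,\qquad\|\pa Z^k(h-h_*)\|_{L^2}\les\ka\nu^{3/2}
\end{equation}
hold for $k\le100$ at all times, and for $k\le N+5$ when $t\le-3$. At all times,
\[
|Z_0^{\le N}\ddot z|+\|\pa^{\le1}Z^{\le N}v\|_{L^2}+\|\pa Z^{\le N}h\|_{L^2}\les\ka^{-1}.
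\]
\item[(iii)] $B(0)=\pm\ka^{-1}$ for $\sigma=\sigma_\pm$, and $|B(0)|<\ka^{-1}$ for $\sigma_-<\sigma<\sigma_+$.
\end{itemize}
\end{prop}
We continue each member of this family to $t>0$ as an exact solution.

\section{Structure of the Gravitational Field}

\subsection{Bootstrap assumptions}
Let $h_S$ be $1-\chi$ times the field $h$ of the Schwarzschild metric of mass $2M$ in harmonic coordinates. It is static and rotation invariant. For $r\ge2$ it satisfies \eqref{gauge} and $\Box h_S=\Lambda(h_S)$. If $h_0$ is the tensor whose only nonzero component is $h_0^{00}=8\ka M(1-\chi)/r$, then $|\nabla^k(h_S-h_0)|\les\ka^2\jb r^{-2-k}$.

Let $\zeta$ be a smooth function of $\nu t$ which vanishes for $t\le-3/\nu$ and equals $1$ for $t\ge-2/\nu$. We decompose
\begin{equation}\label{hdec}
h=h_S+h_1+h_2,\qquad h_1=\Box^{-1}s,\qquad s=\zeta\chi_\ell\,\Box(h-h_S).
\end{equation}
A similar splitting of the source is used in the formal theory \cite{WW}.

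Put $t_-=-1/\nu$ and $\cI=[t_-,t_1]$, where $0\le t_1\le T$. From now on spacetime norms are taken over $\cI\times\R^3$. Define
\[
\|u\|_X=\|\pa u\|_{L^\infty L^2}+\|\jb r^{-1/2}\pa u\|_{L^2L^2}+\|\jb r^{-3/2}u\|_{L^2L^2}+\|u\|_{L^{100/49}L^{300}} .
\]
Until the end of Section \ref{secav} we assume that the solution exists up to time $t_1$ and satisfies
\begin{align}
&\tfrac12\le a/\bar a\le2,\qquad e\le\tfrac12(1+e_0)\qquad\text{on }[0,t_1],\tag{B1}\\
&\|\Upsilon v\|_{L^\infty L^2}\le\ka^{1-\theta/2},\qquad\|h-h_*\|_{L^\infty}\le\ka^{1.65},\qquad\|h_2\|_X\le\ka^{5/3},\tag{B2}\\
&\|\pa Z^{\le N}h\|_{L^2L^2}+\|\pa^{\le1}Z^{\le N}v\|_{L^2L^2}+\|Z_0^{\le N+2}z\|_{L^2}\le\ka^{-3},\tag{B3}\\
&|B|\le\ka^{-1}\qquad\text{on }[0,t_1].\tag{B4}
\end{align}
We shall improve (B1)--(B3). For $t\le t_-$ we use \eqref{databd} in their place.

Set $\bar a=R$ for $t<0$. By (B1) and Proposition \ref{data},
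\begin{equation}\label{orbit}
c\,\bar a\le|z|\le C\bar a,\qquad|\dot z|^2\le C\ka/\bar a .
\end{equation}
In particular \eqref{adm} holds. Consider $\|\dot z\|_{L^\infty}$ and the three norms in (B2). If $Z^{\le N-10}$ is inserted in them, they are $O(\ka^{-200})$. This follows from (B3), Sobolev embedding, Moser's inequality for $h_*$, and \eqref{Kirch} for $h_1$. So \eqref{interp} gives, for $k\le30$,
\begin{equation}\label{low}
|Z_0^k\dot z|\les\nu,\quad\|\Upsilon Z^kv\|_{L^\infty L^2}\les\ka^{1-\theta},\quad|Z^k(h-h_*)|\les\ka^{1.6},\quad\|Z^kh_2\|_X\les\ka^{1.66}.
\end{equation}
For $k\le28$ it follows that $|Z^kv|\les\ka^{1-\theta}\Upsilon^{-1}$ and $|Z^kh_2|\les\ka^{1.66}$.

Since $\int\cT_*dx$ is constant in time, $|Z^kh_*|+\jb r|\pa Z^kh_*|\les\ka\jb r^{-1}$. For $h_*^{0i}$ and for $\pa_th_*$ there is an extra factor $\nu$. As $\ka^{1.6}=\ka\ell^{-2}$, we obtain for $k\le28$
\begin{equation}\label{near}
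|Z^kh|\les\ka\quad\text{everywhere},\qquad|Z^kh|+\jb r|\pa Z^kh|\les\ka\jb r^{-1}\quad\text{for }r\le2\ell .
\end{equation}

\subsection{The near zone}
\begin{lem}\label{h1}
The field $h_1$ vanishes for $r\ge t+4/\nu$. On $\cI\times\R^3$,
\begin{align}
&|\pa^kZ^{\le15}h_1|\les\ka\jb r^{-1}(\jb r^{-1}+\nu)^{2+k},\qquad k=0,1,2,\label{h1bd}\\
&|h_S+h_1-h_*|\les\ka\nu^2.\label{h1N}
\end{align}
For $t\in[t_-,0]$ we have $\|\pa Z^{\le15}h_2\|_{L^2}\les\ka\nu^{3/2}$. These statements do not use the assumption on $h_2$ in \textnormal{(B2)}.
\end{lem}
\begin{proof}
Each term of $\cT-\cT_*$ is negligible or contains one of the factors $h$, $\pa^{\le1}v$, $\dot z^i\dot z^j$. By \eqref{near}, $\Lambda(h)=O(\ka^2\jb r^{-3})$ for $r\le2\ell$. Hence, up to a negligible and exponentially decaying term,
\begin{equation}\label{ssplit}
s=\zeta s_0+s',\qquad s_0=-16\pi\ka\cT_*-\Delta h_0,\qquad|Z^{\le25}s'|\les\ka\nu^2\jb r^{-3}\mathbf 1_{r\le2\ell}.
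\end{equation}
We have $|Z^{\le25}s_0|\les\ka\jb r^{-100}$. All components of $s_0$ have integral zero. For $s_0^{00}$ this is the choice of the mass in $h_0$, for $s_0^{0i}$ it is parity, and for $s_0^{ij}$ it is $\int\Sigma=0$. The first moments of $s_0^{00}$ and $s_0^{ij}$ vanish by parity, and those of $s_0^{0i}$ are $O(\ka\nu)$. These properties are preserved by the $Z$, which commute with $\Box^{-1}$.

In \eqref{Kirch}, on the region $|x-y|\le1$, we move derivatives onto the source. Elsewhere each derivative of the retarded kernel gives a factor $|x-y|^{-1}+\nu$. For $\zeta s_0$ we expand the kernel in $y$ to first order when $|y|\le r/2$. The moment conditions and the second order remainder give \eqref{h1bd}. The contribution of $s'$ is bounded by
\[
\ka\nu^2\int_{|y|\le2\ell}\jb y^{-3}\jb{x-y}^{-1}(\jb{x-y}^{-1}+\nu)^kdy\les\ka\nu^2\jb r^{-1}(\jb r^{-1}+\nu)^k,\qquad k\le2 .
\]
This proves \eqref{h1bd}. On $\cI$ we have $\zeta=1$, so that
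\[
h_S+h_1-h_*=(h_S-h_0)+(\Box^{-1}-\Delta^{-1})(\zeta s_0)+\Box^{-1}s' .
\]
Now \eqref{slow2} gives \eqref{h1N}. For $t\le0$, Lemma \ref{slow} and the embedding $L^{6/5}\subset\dot H^{-1}$ bound the energy norm of this expression by $\ka\nu^{3/2}$. Together with \eqref{databd} this gives the bound for $h_2$.
\end{proof}

\begin{lem}\label{Newton}
On $\cI$ we have
\begin{equation}\label{Neweq}
\Big|Z_0^{\le10}\Big(\ddot z+\frac{\ka Mz}{4|z|^3}\Big)\Big|\les\ka^{1.6},\qquad\|\Upsilon v\|_{L^2}\les\ka,\qquad|h-h_*|\les\ka^{1.66}.
\end{equation}
\end{lem}
\begin{proof}
Pair \eqref{veq} with $\pa_kQ_+$. The function $L_z\pa_kQ_+$ is negligible. By \eqref{low}, all other terms containing $v$ are $O(\nu^2\ka^{1-\theta})$. The term with $\dot z^i\dot z^j$ is negligible by parity. The terms of $\pa_\a(h^{\a\b}\pa_\b\Phi)$ with a time index are $O(\ka\nu^2)$. In the remaining terms we replace $h$ by $h_*$ and integrate by parts. By \eqref{pairT},
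\[
M\ddot z^k=\frac12\int\pa_kh_*\odot\cT_z\,dx+O(\ka^{1.6})=\pa_k\mathcal U(0)+\pa_k\mathcal U(2z)+O(\ka^{1.6}).
\]
The same bound holds for $Z_0^{\le10}$ of the error. Since $\nabla\mathcal U(0)=0$, Lemma \ref{Newpot} gives the first claim.

Next write \eqref{veq} as an equation for $L_zv$. By \eqref{adm}, \eqref{low}, \eqref{near} and $|\ddot z|\les\ka$, every other term is $O(\ka)$ in the norm $\|\Upsilon\cdot\|_{L^2}$. This includes $\pa_t^2v=\nu^2Z_0^2v$. The second claim follows from \eqref{ellest} and \eqref{orth}. The third follows from \eqref{h1N} and $|h_2|\les\ka^{1.66}$.
\end{proof}
This improves the first two bounds in (B2).

\subsection{The wave zone}
Put $u=t-r$ and define the quadrupole wave form $f(u,\om)$ by
\begin{equation}\label{deff}
f^{ij}=2\ka\ddot I^{ij}(u),\qquad f^{0i}=\om_jf^{ij},\qquad f^{00}=\om_i\om_jf^{ij}.
\end{equation}
Let $\Omega=x^1\pa_2-x^2\pa_1$, and let $\Lie_\xi$ denote the Lie derivative along $\xi$.

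\begin{lem}\label{wave}
For $r\ge r_*$ and $u\ge t_-$,
\begin{equation}\label{waveas}
|\pa^k(h_1-f/r)|\les\ka^{1.1}\nu^{2+k}r^{-1}\quad(k=1,2),\qquad|\Lie_\Omega(h_1-f/r)|\les\ka^{1.1}\nu^2r^{-1}.
\end{equation}
In the same region, with a constant independent of $R$,
\begin{equation}\label{sharp}
|\pa^2h_1|\le C\ka^3\,\bar a(t)^{-4}\,r^{-1}.
\end{equation}
\end{lem}
\begin{proof}
Let $m,m_k,m_{kl}$ be the integrals of $-s/4\pi$ against $1,y^k,y^ky^l$. Taylor's formula in \eqref{Kirch} gives
\[
h_1=\frac{m(u)}r-\pa_k\frac{m_k(u)}r+\frac12\pa_k\pa_l\frac{m_{kl}(u)}r+\text{remainder}.
\]
This expansion commutes with rotations, and applying $\Lie_\Omega$ to $s$ costs a factor $\jb y$. By \eqref{ssplit}, the remainder and its derivative $\Lie_\Omega$ are therefore $O(\nu^3(\ka+\ka\nu^2\ell^4)r^{-1})$. Each $\pa$ gives a further factor $\nu$.

We have $|m_k|\les\ka\nu$ and $|m_{kl}|\les\ka$. So the terms in which $\pa_k$ or $\pa_l$ falls on $r^{-1}$ or on $\om$ are $O(\ka\nu r^{-2})$. They are smooth in $\om$, so $\Lie_\Omega$ does not increase them. All these errors are allowed in \eqref{waveas}, since $r^{-1}\le\ka^{0.1}\nu$. It remains to study
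\begin{equation}\label{multi}
r^{-1}\Big(m+\om_k\dot m_k+\frac12\om_k\om_l\ddot m_{kl}\Big)(u).
\end{equation}
The following bounds also hold after several applications of $Z_0$.

By parity, $m^{0i},m_k^{00},m_k^{ij},m_{kl}^{0i}$ vanish. From \eqref{ssplit} and the vanishing of the zeroth and first moments of $\Sigma$,
\begin{gather*}
m_k^{0i}=8\ka M\dot z^iz^k+O(\ka\nu^2\ell),\\
m_{kl}^{00}=4\ka I^{kl}+\text{const}+O(\ka\nu^2\ell^2),\qquad m_{kl}^{ij}=\text{const}+O(\ka\nu^2\ell^2).
\end{gather*}
By \eqref{Neweq}, $\ddot z$ is parallel to $z$ up to $O(\ka^{1.6})$. Hence $\dot m_k^{0i}=2\ka\ddot I^{ik}+O(\ka^{1.1}\nu^2)$.

For the monopoles we use \eqref{gauge}, by which $\tau=\Box h$ is divergence free. (For $t<0$ this holds up to $O(\ka^{1000})$.) By \eqref{heq}, \eqref{h1bd}, \eqref{near} and \eqref{low},
\[
\int_{\ell\le r\le2\ell}|\tau|\,dx\les\ka^2\ell^{-1}+\ka\ell^{1/2}\|\pa Z^{\le1}h_2\|_{L^2}\les\ka^{2.3}.
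\]
Therefore $\dot m^{00}=O(\ka^{2.3}\ell^{-1})=O(\ka^{1.1}\nu^3)$. Since $m^{00}=O(\ka\nu^2)$, and since the tensor with the single component $m^{00}(u)/r$ is rotation invariant, this term is an allowed error in \eqref{waveas}.

Next, integrate $\pa_t^2\tau^{00}=\pa_k\pa_l\tau^{kl}$ against $\chi_\ell y^iy^j$, and note that $\int\chi_\ell\Delta h_S^{ij}=O(\ka^2\ell^{-1})$. This gives
\[
m^{ij}=\tfrac12\ddot m_{ij}^{00}+O(\ka^{2.3})=2\ka\ddot I^{ij}+O(\ka^{2.3}).
\]
Inserting these formulas into \eqref{multi} proves \eqref{waveas}.

Finally, \eqref{orbit} and \eqref{Neweq} give $|\pa_u^4I(u)|\le C\ka^2\bar a(u)^{-4}\le C\ka^2\bar a(t)^{-4}$. All other contributions to $\pa^2h_1$ are $O(\ka^{1.1}\nu^4r^{-1})$, which is smaller than $\ka^3R^{-4}r^{-1}$. This proves \eqref{sharp}.
\end{proof}

\subsection{Bounds for the coefficients}
On $\cI$ the remainder solves $\Box h_2=(1-\chi_\ell)(\Lambda(h)-\Lambda(h_S)-16\pi\ka\cT+\fe_1)$. The last two terms are $O(\ka^{50})$ in $L^2_x\cap L^\infty_x$, together with their first derivatives, and we omit them. Put $\tilde h=h_S+h_1$. Estimating $\Lambda(\tilde h)-\Lambda(h_S)$ by \eqref{h1bd}, we get $\Box h_2=F_1+F_2+F_3$ with
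\begin{equation}\label{h2eq}
\begin{split}
|F_1|&\les\ka^2r^{-2}(r^{-1}+\nu)^4\,\mathbf 1_{\ell\le r\le t+4/\nu},\\
|F_2|&\le C|h||\pa^2h_2|+C(|\pa h|+|\pa\tilde h|)|\pa h_2|,\\
|F_3|&\le C(|\pa^2\tilde h|+|\pa\tilde h|^2)|h_2| .
\end{split}
\end{equation}
Define
\[
\gamma(t)=\ka^3+\ka^{-0.1}\sup_{t'\in\cI}\e^{-\nu|t-t'|}\|Z^{\le5}h_2(t')\|_{L^{300}},\qquad W_0=\jb r^{-1}+\gamma,\qquad W_1=\jb r^{-3}+\gamma .
\]
On each cell these functions are constant up to a bounded factor.

\begin{lem}\label{coef}
We have $\gamma\les\ka^{3/2}$ and $\int_\cI\gamma\,dt\les1$. Moreover
\begin{align}
&|Z^{\le2}h|\les\ka\jb r^{-1}+\ka^{0.1}\gamma,\qquad\nu^{-1}|\pa^2h|\les\ka^{0.1}W_0,\label{C1}\\
&|Z_0Z^{\le1}h|\les\ka^{-2\theta}W_1,\qquad|\nabla h|+\jb r^{-1}|h|\les\ka\jb r^{-2}+\ka^{0.1}W_1.\label{C2}
\end{align}
\end{lem}
\begin{proof}
The first bound follows from \eqref{low}. By Sobolev embedding on intervals of length $1/\nu$ and H\"older's inequality,
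\[
\int_\cI\gamma\,dt\les1+\ka^{-0.1}\|Z^{\le6}h_2\|_{L^1L^{300}}\les1+\ka^{-0.1}T^{0.51}\ka^{1.66}\les1 .
\]
For $\tilde h$, the bounds \eqref{C1} and \eqref{C2} follow from \eqref{h1bd}, from $Z_0h_S=0$, and from
\[
W_1\ge\jb r^{-3}+\ka^3\ge\ka^2\jb r^{-1}.
\]
For $h_2$ we have $|Z^{\le4}h_2|\les\ka^{0.1}\gamma$. This covers everything except $\nu^{-1}\nabla^2h_2$.

The equation for $h_2$ and its gradient give $\|\Delta h_2\|_{W^{1,300}}\les\ka^{3.7}+\nu^2\|Z^{\le3}h_2\|_{L^{300}}$. By the Calder\'on-Zygmund and Sobolev inequalities, $|\nabla^2h_2|\les\nu\ka^{0.1}\gamma$.
\end{proof}

\section{Energy Estimates on the Dynamical Background}
The index $n=0$ will refer to the wave operator $P_0$, and $n=1$ to the Klein-Gordon operator $P_1$. Put
\[
|w|_0^2=|\pa w|^2+\jb r^{-2}w^2,\qquad|w|_1^2=|\pa w|^2+w^2,\qquad\mathsf E_n=\sup_{t\in\cI}\int|w|_n^2dx,
\]
\[
\|w\|_n^2=\iint W_n|w|_n^2,\qquad\tn w_n^2=\mathsf E_n+\|w\|_n^2,\qquad\|F\|_{n*}=\inf_{F=F'+F''}\Big(\|W_n^{-1/2}F'\|_{L^2L^2}+\|F''\|_{L^1L^2}\Big).
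\]
For $n=0$ we assume $w(t)\in L^6$, so that Hardy's inequality holds. For $\rho\ge1$ let
\[
\mathsf M_\rho=\iint_{r\le2\rho}\rho^{-1}|\nabla w|^2+\rho^{-3}w^2 .
\]

\subsection{Local energy estimates}
\begin{lem}\label{Mor}
For $n=0,1$,
\begin{align}
\mathsf M_\rho&\les\mathsf E_n+\|P_nw\|_{n*}\tn w_n+\iint(|\nabla h|+\jb r^{-1}|h|)|w|_n^2+n\rho^{-1}\|\Xi w\|_{L^2L^2}^2,\label{Mor1}\\
\tn w_n^2&\les\mathsf E_n+\|P_nw\|_{n*}\tn w_n+\sup_{\rho\ge1}\mathsf M_\rho.\label{Mor2}
\end{align}
\end{lem}
\begin{proof}
Let $\psi=(\rho^2+r^2)^{1/2}$. Multiply $P_nw$ by $\nabla\psi\cdot\nabla w+\frac12(\Delta\psi)w$, which is bounded by $C|w|_n$, and integrate by parts. For $h=0$ we obtain boundary terms bounded by $C\mathsf E_n$, and the integral of
\[
\nabla^2\psi(\nabla w,\nabla w)-\tfrac14(\Delta^2\psi)w^2+\tfrac n2(\nabla\psi\cdot\nabla\cV)w^2 .
\]
Here $\nabla^2\psi\ge\rho^2\psi^{-3}$, $-\Delta^2\psi=15\rho^4\psi^{-7}$ and $|\nabla\psi\cdot\nabla\cV|\les\rho^{-1}\Xi^2$. The multiplier is a skew-adjoint spatial operator. Hence in each bulk term containing $h$, a spatial derivative falls either on $h$ or on the coefficients of the multiplier. This proves \eqref{Mor1}.

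The part of $\|w\|_n^2$ with the weight $\gamma$ is $O(\mathsf E_n)$, and so is the part where $r\ge\ka^{-3}$. In the rest, the terms with $\nabla w$ and $w$ are bounded by the sum of $\mathsf M_\rho$ over the $O(1)$ dyadic numbers $\rho\le\ka^{-3}$. The term with $\pa_tw$ is then recovered by multiplying $P_nw$ by $\jb r^{-1-2n}w$. This proves \eqref{Mor2}.
\end{proof}

The energy identity for $P_0$ has an error bounded by $\iint|\pa_th||\pa w|^2$. By \eqref{C1}, this error and the one in \eqref{Mor1} are $O(\ka^{0.1}\|w\|_0^2)$. Hence
\begin{equation}\label{waveest}
\tn w_0\les\|\pa w(t_-)\|_{L^2}+\|P_0w\|_{0*} .
\end{equation}
The same holds for $\Box$. For this operator we can add the Strichartz norm $L^{100/49}L^{300}$, which is admissible for data of finite energy. Indeed, since $\int\gamma\les1$, a source with finite norm $\|\cdot\|_{0*}$ splits into a part in $L^1L^2$ and a part in $\jb r^{-1/2}L^2L^2$. For the latter we combine the dual of the homogeneous estimate \eqref{waveest} with the Strichartz estimate and the Christ-Kiselev lemma \cite{CK}. The lemma applies because $100/49>2$. Thus
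\begin{equation}\label{Xest}
\|w\|_X\les\|\pa w(t_-)\|_{L^2}+\|\Box w\|_{0*} .
\end{equation}

\begin{prop}\label{KG}
If $w$ is even in $x$ and vanishes for $t$ near $t_-$, then
\[
\tn w_1\les\ka^{-1/30}\big(\|P_1w\|_{1*}+\|d(w)\|_{L^2\cap L^\infty}\big).
\]
\end{prop}
\begin{proof}
Let $\epsilon=\ka^{1/100}$ and
\[
\Theta=\epsilon^{1/2}\tn w_1+\epsilon^{-5/2}\big(\|P_1w\|_{1*}+\|d(w)\|_{L^2\cap L^\infty}\big).
\]
Multiply $P_1w$ by $\pa_tw$. By \eqref{C2} and \eqref{adm}, $|\pa_th|+|\pa_t\cV|\les\ka^{0.1}W_1$. So \eqref{coer} gives
\[
\mathsf E_1\les\ka^{0.1}\tn w_1^2+\|P_1w\|_{1*}\tn w_1+\|d(w)\|_{L^\infty}^2\les\epsilon^2\Theta^2 .
\]

The static attraction enters \eqref{Mor1} through the term $\ka\jb r^{-2}$ in \eqref{C2}. Separating the regions $\jb r\le\epsilon/\ka$ and $\jb r\ge\epsilon/\ka$, we have
\[
\ka\jb r^{-2}\le\epsilon\jb r^{-3}+\epsilon^{-2}\ka^3 .
\]
Since $\ka^3T\les1$, this term contributes $O(\epsilon\tn w_1^2+\epsilon^{-2}\mathsf E_1)=O(\Theta^2)$. Lemma \ref{Mor} now yields
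\begin{equation}\label{KG1}
\mathsf M_\rho\les\Theta^2+\rho^{-1}\|\Xi w\|_{L^2L^2}^2,\qquad\tn w_1\les\Theta+\|\Xi w\|_{L^2L^2}.
\end{equation}

To estimate $\Xi w$, take $\rho=\epsilon/\ka$. We have
\[
(\pa_t^2+L_z)(\chi_\rho w)=\chi_\rho P_1w-[\Delta,\chi_\rho]w-\pa_\a(\chi_\rho h^{\a\b}\pa_\b w)+(\pa_\a\chi_\rho)h^{\a\b}\pa_\b w-\chi_\rho(D-1)w .
\]
For $r\le2\rho$, Lemma \ref{coef} gives
\[
\jb r^{1/2}\les W_1^{-1/2},\qquad\jb r^{1/2}|h|\les\big(\ka\rho+(\gamma\rho)^{1/2}\big)W_1^{1/2}\les\epsilon W_1^{1/2}.
\]
Also $\|\jb r^{1/2}[\Delta,\chi_\rho]w\|_{L^2L^2}^2\les\mathsf M_\rho$. We apply Lemma \ref{flatKG}, commuting $\pa_\a$ with $G$ in the third term. Up to negligible multiples of $\tn w_1$,
\[
\|\Xi w\|_{L^2L^2}\les\ka^{-\theta}\big(\|P_1w\|_{1*}+\mathsf M_\rho^{1/2}+\epsilon\tn w_1\big)+\|d(w)\|_{L^2}.
\]
Insert the first bound of \eqref{KG1} and absorb the term with $\rho^{-1}$. This gives $\|\Xi w\|_{L^2L^2}\les\ka^{-\theta}\Theta$, and hence $\tn w_1\les\ka^{-\theta}\Theta$. The result follows, because $\ka^{-\theta}\epsilon^{1/2}=\ka^{0.004}$ and $\ka^{-\theta}\epsilon^{-5/2}\le\ka^{-1/30}$.
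\end{proof}

\subsection{Estimate of the remainder $h_2$}
\begin{prop}\label{h2}
We have $\|h_2\|_X\les\ka^{1.7}$. For $t_1=0$ this holds without the assumption on $h_2$ in \textnormal{(B2)}.
\end{prop}
\begin{proof}
We apply \eqref{Xest} to \eqref{h2eq}. The initial energy norm is $O(\ka\nu^{3/2})$ by Lemma \ref{h1}. By direct integration, and by \eqref{C1} and \eqref{low},
\[
\|r^{1/2}F_1\|_{L^2L^2}\les\ka^2T^{1/2}(\ell^{-4}+\nu^4)\les\ka^{1.7},\qquad\|F_2\|_{0*}\les\ka^{0.1}\|Z^{\le1}h_2\|_X\les\ka^{1.76}.
\]
By \eqref{h1bd} and \eqref{sharp}, the coefficient of $|h_2|$ in $F_3$ is at most
\[
O(\ka\jb r^{-2})+O(\ka\nu^4r^{-1})\mathbf 1_{-4/\nu\le t-r\le t_-}+C\ka^3\bar a(t)^{-4}r^{-1}.
\]
The first term contributes $O(\ka\|h_2\|_X)$ to $\|F_3\|_{0*}$. The second contributes $O(\ka\nu^{7/2}\|h_2\|_{L^1L^\infty})=O(\ka^2)$.

The third term is not small. We put it in $L^1L^2$ and use the energy inequality and Hardy's inequality, whose constants do not depend on $R$. We get
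\[
\|\pa h_2(t)\|_{L^2}\le O(\ka^{1.7})+C\int_{t_-}^t\ka^3\bar a^{-4}\|\pa h_2\|_{L^2}\,dt' .
\]
The first equation in \eqref{Peters} implies
\begin{equation}\label{logR}
\int_\cI\ka^3\bar a^{-4}dt\le C\log R .
\end{equation}
So Gronwall's inequality loses only a power of $R$. Hence the third term also contributes $O(\ka^{1.7})$ in $L^1L^2$, and \eqref{Xest} gives the result.

If $t_1=0$, the last bound of Lemma \ref{h1} shows directly that $\|F_2+F_3\|_{L^1L^2}\les\nu^{-1}\ka^2\nu^{3/2}$.
\end{proof}
All of (B2) has now been improved.

\subsection{Estimates of higher Sobolev norms}
Define
\[
\bH=\tn{Z^{\le N}h}_0,\quad\bV=\|Z^{\le N}v\|_1,\quad\bV'=\|W_1^{1/2}\pa^{\le2}Z^{\le N-1}v\|_{L^2L^2},\quad\bA=\nu^2\|Z_0^{\le N+2}z\|_{L^2},
\]
\[
\cR=\bH+\ka^\theta\bA+\ka^{1/2}\bV .
\]
These quantities are finite, and $\bV'\les\bV\les\bV'+\|Z_0^Nv\|_1$.

\begin{prop}\label{top}
We have $\bA\les\ka^{-1}$, $\bV\les\ka^{-26/25}$ and $\cR\les\ka^{\theta-1}$. Moreover
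\begin{equation}\label{trans}
|\dot B-\la B|\les\ka^{\theta-1}\qquad\text{on }[0,t_1].
\end{equation}
\end{prop}
Since $W_n\ge\ka^3$, the left side of (B3) is then $O(\ka^{-2.54})$, which improves (B3).

\begin{proof}
All products are estimated by \eqref{Moser} on each cell and then summed. One factor is put in $L^2$ with many derivatives, and the others in $L^\infty$. For the latter we use Lemma \ref{coef} and
\begin{equation}\label{sups}
|\dot z|\les\ka^{1/2},\qquad|\ddot z|+|Z^{\le3}h|\les\ka,\qquad|Z^{\le3}v|\les\ka^{1-\theta}\Upsilon^{-1}.
\end{equation}
With up to $N$ derivatives $Z_0$, the $L^2$ norms of $z$, $\dot z$, $\ddot z$ are bounded by $\nu^{-2}\bA$, $\nu^{-1}\bA$, $\bA$ respectively. A soliton profile centered at $\pm z$ therefore costs $\jb r^{-100}\nu^{-2}\bA$ when it takes the derivatives. For the summation we use $W_0\ge W_1$ and
\begin{equation}\label{sum}
W_1^{-1/2}\Upsilon^{-1}\les W_1^{1/2},\qquad\|W_1^{-1/2}\Upsilon^{-1}Z^kh\|_{L^2L^2}\les\bH\quad(1\le k\le N).
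\end{equation}
To check the second bound, use the term $\jb r^{-2}w^2$ of $|w|_0^2$ for $r\le1/\ka$. For $r\ge1/\ka$ use $|Z^kh|\le\nu^{-1}|\pa Z^{k-1}h|$ and $\Upsilon^{-1}=\ka^{100}$. If $\Upsilon^{-1}$ is replaced by $\jb r^{-100}$, the bound also holds for $k=0$.

Every term of $F$ in \eqref{defF} is $O(\ka\Upsilon^{-1})$. Since $\ka^{1-\theta}\nu^{-2}=\ka^{1/2}\nu^{-1}=\ka^\theta$, these rules give
\begin{equation}\label{Ftop}
\|W_1^{-1/2}Z^{\le N}F\|_{L^2L^2}\les\cR,\qquad\|W_1^{-1/2}Z^{\le N}(\ddot z\cdot\nabla Q_\pm)\|_{L^2L^2}\les\bA .
\end{equation}
Let $\Psi$ be one of $\cV$, $\nabla Q_+$, $Y_+$. Then $|Z_0\Psi|\les\ka^\theta\jb r^{-100}$. Hence, for $j+k\le N$,
\begin{equation}\label{comm}
\|\jb r^{10}\,\pa^{\le1}\nabla^k[Z_0^j,\Psi]v\|_{L^2L^2}\les\ka^\theta(\bV'+\bA).
\end{equation}

\emph{Step 1. The metric.} Equation \eqref{heq} has the form $P_0h=16\pi\ka\cT+\tilde A(h)(\pa h,\pa h)-\fe_1$. Apply $Z^k$, $k\le N$. On a cell, the commutator and the quadratic term are bounded by
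\[
\|Z^{\le2}h\|_\infty\|\pa h\|_{(N)}+\big(\|\pa^2h\|_\infty+\|\pa h\|_\infty^2\big)\|Zh\|_{(N-1)}\les\ka^{0.1}W_0\|\pa h\|_{(N)} .
\]
Here we used $\|Zh\|_{(N-1)}\les\nu^{-1}\|\pa h\|_{(N)}$ and \eqref{C1}. Since $|\pa^{\le1}\phi|\les\Upsilon^{-1}$, \eqref{sum} gives $\|Z^{\le N}\cT\|_{0*}\les\nu^{-2}\bA+\bV+\bH$. By \eqref{waveest} and Proposition \ref{data}, after absorbing small multiples of $\bH$,
\begin{equation}\label{S1}
\bH\les1+\ka^{2\theta}\bA+\ka\bV .
\end{equation}

\emph{Step 2. The discrete modes.} Divide \eqref{veq} by $1+h^{00}$, the coefficient of $\pa_t^2v$. This gives
\[
\pa_t^2v+L_zv=\ddot z\cdot(\nabla Q_+-\nabla Q_-)+\tilde F+(1+h^{00})^{-1}\fe_2 .
\]
Here $\tilde F$ is the sum of $(1+h^{00})^{-1}F$ and of terms in which a factor $h$ or $\pa h$ multiplies $\ddot z\cdot\nabla Q_\pm$ or $\pa^{\le1}v$, or a factor $h$ multiplies $\nabla\pa v$.

Pair this equation with $\Psi=\nabla Q_+$ or $\Psi=Y_+$. In the terms with $\nabla\pa v$, integrate by parts once in space. We obtain $\|Z_0^N(\tilde F,\Psi)\|_{L^2}\les\cR$. The same bound holds for $Z_0^N(\pa^{\le1}v,\pa_t\Psi)$ and for $Z_0^N(v,\pa_t^2\Psi)$. Differentiating \eqref{orth} twice gives
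\[
(\pa_t^2v,\nabla Q_+)=-2(\pa_tv,\pa_t\nabla Q_+)-(v,\pa_t^2\nabla Q_+).
\]
So the pairing with $\nabla Q_+$ shows that $\|Z_0^N\ddot z\|_{L^2}\les\cR+\ka^{-1}$. Intermediate derivatives of $z$ are controlled by interpolation, and $\nu^2\|z\|_{L^2}\les\ka^{-1}$. Thus
\begin{equation}\label{S2}
\bA\les\cR+\ka^{-1}.
\end{equation}

In the pairing with $Y_+$ the term with $\ddot z$ is negligible, because $(\nabla Q,Y)=0$. Hence $y_\pm=Z_0^N\a_\pm$ satisfy
\begin{equation}\label{ypm}
\dot y_\pm=\pm\la y_\pm+q_\pm,\qquad\|q_\pm\|_{L^2(\cI)}\les\cR+\ka^{-1},\qquad\|q_+\|_{L^2([-1,t_1])}\les\cR .
\end{equation}
The last bound holds because $\fe_2=0$ for $t\ge-2$. We solve for $y_-$ forward from $t_-$, where it is $O(1)$ by \eqref{databd}. We solve for $y_+$ backward from $t_1$, where $|y_+(t_1)|\les|B(t_1)|+\|q_+\|_{L^2}$. By (B4),
\[
\|y_\pm\|_{L^2\cap L^\infty}\les\cR+\ka^{-1}.
\]
Now $2\la(v,Y_+)=\a_+-\a_-$. Using \eqref{orth}, \eqref{comm} and the embedding $H^1(\cI)\subset L^\infty(\cI)$, we obtain
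\begin{equation}\label{dtop}
\|d(Z_0^Nv)\|_{L^2\cap L^\infty}\les\cR+\bV'+\ka^{-1},\qquad\|(Z_0^jv,\nabla Q_+)\|_{L^2}\les\ka^\theta(\bV'+\bA)\quad(j\le N).
\end{equation}

\emph{Step 3. Spatial derivatives.} The terms of $\bV'$ in which $\pa^{\le2}$ contains $\pa_t=\nu Z_0$ are $O(\nu\bV)$. For the others, let $j+k=N-1$. Apply \eqref{ellest} at each time, with the weight $W_1^{1/2}$, to
\[
L_zZ_0^jv=Z_0^j\big(P_1v-\pa_t^2v-\pa_\a(h^{\a\b}\pa_\b v)-(D-1)v\big)+[Z_0^j,\cV]v .
\]
The term $\pa_t^2v$ contributes $O(\nu\bV)$. The terms with $h$ contribute $O(\ka\bV+\bH)$. The rest is bounded by \eqref{Ftop}, \eqref{comm}, \eqref{dtop} and Proposition \ref{data}. After absorbing $\ka^\theta\bV'$,
\begin{equation}\label{S3}
\bV'\les\bH+\bA+\nu\bV+\ka^{-1}.
\end{equation}

\emph{Step 4. The highest time derivative.} On a cell, $[Z_0^N,\pa_\a h^{\a\b}\pa_\b+D]v$ is bounded by
\[
\|Z_0Z^{\le1}h\|_\infty\|\pa^{\le2}v\|_{(N-1)}+\|\pa^{\le2}v\|_\infty\big(\|Zh\|_{(N-1)}+\|\pa h\|_{(N)}\big).
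\]
The static part of $h$ does not appear in the first coefficient. By \eqref{C2}, \eqref{sum}, \eqref{Ftop} and \eqref{comm},
\[
\|P_1Z_0^Nv\|_{1*}\les\ka^{-2\theta}\bV'+\cR+\bA+\ka^{-1}.
\]
Cut $Z_0^Nv$ off on $[t_-,t_-+1]$. By \eqref{databd} this costs $O(1)$. Proposition \ref{KG}, \eqref{dtop} and \eqref{S3} then give $\bV\les\ka^{-1/25}(\bH+\bA+\nu\bV+\ka^{-1})$. Hence
\begin{equation}\label{S4}
\bV\les\ka^{-1/25}(\bH+\bA+\ka^{-1}).
\end{equation}

From \eqref{S1} and \eqref{S4} we get $\cR\les\ka^\theta(\bA+\ka^{-1})$. Then \eqref{S2} gives $\bA\les\ka^{-1}$, and the other two bounds follow. Finally $\dot B-\la B=\int_{t-1}^tq_+$, so \eqref{trans} follows from \eqref{ypm}.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Balance of energy and angular momentum}
Let $\mathbb I$ be the trace-free part of $I$, and let $\varepsilon_{ijk}$ be the alternating symbol.

\begin{prop}\label{balance}
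For $0\le t\le t_1$,
\begin{align*}
E(t)-E(0)&=-\frac\ka5\int_0^t\dddot{\mathbb I}^{jk}\dddot{\mathbb I}^{jk}\,dt'+O(\ka^{1.09}),\\
J(t)-J(0)&=-\frac{2\ka}5\int_0^t\varepsilon_{3jk}\ddot{\mathbb I}^{jl}\dddot{\mathbb I}^{kl}\,dt'+O(\ka^{0.59}).
\end{align*}
\end{prop}
\begin{proof}
The system \eqref{EKG} is the Euler-Lagrange system of
\[
\mathfrak L=\mathfrak L_g-\tfrac12\fg^{\a\b}\pa_\a\phi\pa_\b\phi-DV(\phi),
\]
where $\mathfrak L_g$ is Einstein's first order Lagrangian. It is $\ka^{-1}$ times a quadratic form in $\pa h$ with coefficients smooth in $h$, and it is Poincar\'e invariant. After adding a constant multiple of the divergence $\pa_\a h^{\b\mu}\pa_\b h^\a_{\ \mu}-\pa_\a h^{\a\mu}\pa^\b h_{\b\mu}$, its quadratic part is (see \cite{Goldberg})
\[
-\frac1{64\pi\ka}\big(\pa_\a h\odot\pa^\a h-2\pa_\a h^{\a\mu}\pa^\b h_{\b\mu}\big).
\]
Let $p^\a[h]=\pa\mathfrak L_g/\pa(\pa_\a h)$. In the gauge \eqref{gauge},
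\begin{equation}\label{mom}
p^\a[h]\cdot k=-\frac1{32\pi\ka}\pa^\a h\odot k+O(\ka^{-1}|h||\pa h||k|).
\end{equation}
For $\xi=\pa_t$ and $\xi=\Omega$, Noether's current
\[
j^\a_\xi=p^\a[h]\cdot\Lie_\xi h-\fg^{\a\b}\pa_\b\phi\,\xi\phi-\xi^\a\mathfrak L
\]
is exactly conserved for $t\ge0$. Put $\mathcal P_\xi(t)=\int\chi_{r_*}j^0_\xi\,dx$ and $h'=h_1+h_2$. Then $\Lie_\xi h=\Lie_\xi h'$, and
\begin{equation}\label{Liebd}
|\Lie_{\pa_t}h|\le|h'|_0,\qquad|\Lie_\Omega h|\le C\jb r|h'|_0 .
\end{equation}

\emph{The charges.} The matter part of $j^0_{\pa_t}$ is $-\frac12\fg^{00}(\pa_t\phi)^2+\frac12\fg^{ij}\pa_i\phi\pa_j\phi+DV(\phi)$. Expand its integral around $\Phi$. Since $Q$ is a critical point of the static energy, the static term linear in $v$ is negligible. By \eqref{low} and \eqref{pairT}, the integral equals
\[
2M+M|\dot z|^2-\frac12\int h_*\odot(\cT_z+\cT_{-z})\,dx+O(\ka^{1.6}).
\]
The gravitational part is $(64\pi\ka)^{-1}\sum_\a\pa_\a h\odot\pa_\a h$ plus cubic terms whose integral is $O(\ka^2)$. By \eqref{h1bd} and \eqref{low}, the region $r\ge\ell$ contributes $O(\ka\ell^{-1})$. The same is true with $h_*$ in place of $h$. In the region $r\le\ell$ we may replace $h$ by $h_*$, at a cost $O(\ka^{1.6}\ell)$. The terms with $\pa_th_*$ or $h_*^{0i}$ are $O(\ka\nu^2)$. Integration by parts then gives $\frac14\int h_*\odot(\cT_z+\cT_{-z})dx+O(\ka^{1.3})$. By Lemma \ref{Newpot},
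\begin{equation}\label{PE}
\mathcal P_{\pa_t}=2M+M|\dot z|^2-\mathcal U(0)-\mathcal U(2z)+O(\ka^{1.3})=\text{const}+E+O(\ka^{1.3}).
\end{equation}

For $\Omega$, the matter part is $\int\pa_t\Phi\,\Omega\Phi\,dx+O(\ka)=-J+O(\ka)$. On $r\le2r_*$, both $\pa h$ and $\jb r|h'|_0$ are $O(\ka)$ in $L^2$. So the gravitational part is $O(\ka)$, and
\begin{equation}\label{PJ}
\mathcal P_\Omega=-J+O(\ka).
\end{equation}

\emph{The fluxes.} Both vector fields are tangent to the cylinders $r=\text{const}$. On the shell $r_*\le r\le2r_*$ we have $|\pa^{\le1}\phi|\les\ka^{60}$. Hence
\[
\mathcal P_\xi(t)-\mathcal P_\xi(0)=\int_0^t\!\!\int(\pa_r\chi_{r_*})\,p^r[h]\cdot\Lie_\xi h'\,dxdt'+O(\ka^{10}).
\]
We write
\[
p^r[h]=p^r[h_S]-\frac1{32\pi\ka}\pa_rh'\odot(\cdot)+O(|h'|_0),
\]
using \eqref{mom} and $|h|+\jb r|\pa h_S|\les\ka$. The term $p^r[h_S]$ is invariant under $\xi$. It contributes zero for $\xi=\Omega$. For $\xi=\pa_t$ it contributes boundary terms in time, of size $O(\sup_{r\ge r_*}|h'|)=O(\ka^{1.66})$.

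Let $\|\cdot\|$ be $r_*^{-1/2}$ times the $L^2$ norm over the shell and over $[0,t]$. By \eqref{h1bd} and \eqref{low},
\[
\|\,|h_1|_0\|\les\ka\nu^3T^{1/2}\les\ka^{1-3\theta},\qquad\|\,|h_2|_0\|\les\ka^{1.66}.
\]
For $\xi=\pa_t$, the following contributions are therefore $O(\ka^{1.65})$: the term $O(|h'|_0)$, all remaining terms containing $h_2$, and the term quadratic in $h_1$ for $t'\le2r_*$. For $\xi=\Omega$ they are $O(r_*\ka^{1.65})=O(\ka)$, by \eqref{Liebd}.

In the remaining term we use Lemma \ref{wave}. The resulting error is $O(\ka^{1.1}\nu^6T)=O(\ka^{1.09})$ for $\pa_t$, and $O(\ka^{1.1}\nu^5T)=O(\ka^{0.59})$ for $\Omega$. Shifting the range of $u$ by $O(r_*)$ costs less than this. Since $\int\pa_r\chi_{r_*}dr=-1$, we find, up to these errors,
\begin{equation}\label{flux}
\mathcal P_\xi(t)-\mathcal P_\xi(0)=-\frac1{32\pi\ka}\int_0^t\!\!\int_{\mathbb S^2}\pa_uf\odot\Lie_\xi f\,d\om\,du .
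\end{equation}

For a symmetric matrix $\mathsf A$, let $f_{\mathsf A}$ be the tensor with components $\mathsf A^{ij}$, $\om_j\mathsf A^{ij}$, $\om_i\om_j\mathsf A^{ij}$, as in \eqref{deff}. Taking $\om$ along a coordinate axis, one sees that $f_{\mathsf A}\odot f_{\mathsf B}$ is the inner product of the trace-free parts of the restrictions of $\mathsf A$ and $\mathsf B$ to $\om^\perp$. This is given by a projection of rank two on the irreducible five dimensional space of trace-free symmetric matrices. So its mean over $\mathbb S^2$ is $\frac25$ of the inner product of the trace-free parts of $\mathsf A$ and $\mathsf B$. Moreover
\[
\Lie_\Omega f_{\mathsf A}=-f_{[\mathsf O,\mathsf A]},\qquad\text{where }\Omega^k=\mathsf O_{kj}x^j,\quad\mathsf O_{kj}=\varepsilon_{3jk}.
\]
The right side of \eqref{flux} thus equals $-\frac\ka5\int\dddot{\mathbb I}^{jk}\dddot{\mathbb I}^{jk}$ for $\pa_t$, and $\frac{2\ka}5\int\varepsilon_{3jk}\ddot{\mathbb I}^{jl}\dddot{\mathbb I}^{kl}$ for $\Omega$. The proposition follows from \eqref{PE} and \eqref{PJ}.
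\end{proof}

\subsection{Averaging}\label{secav}
For an exact solution of $\ddot z=-\ka Mz/(4|z|^3)$ with $J>0$ and elements $(a,e)$, the means over one period of the two loss rates in Proposition \ref{balance} are elementary integrals. They were evaluated in \cite{PM}, \cite{Peters}:
\[
\mathcal F_E=\frac{64}5\frac{\ka^4M^5\big(1+\frac{73}{24}e^2+\frac{37}{96}e^4\big)}{a^5(1-e^2)^{7/2}},\qquad\mathcal F_J=\frac{32\sqrt2}5\frac{\ka^{7/2}M^{9/2}\big(1+\frac78e^2\big)}{a^{7/2}(1-e^2)^2}.
\]
By \eqref{elements}, the system $\dot E=-\mathcal F_E$, $\dot J=-\mathcal F_J$ is the same as \eqref{Peters}.

\begin{lem}\label{aver}
On $[0,t_1]$ we have $|\log(a/\bar a)|+|e^2-\bar e^2|\les\ka^{0.09}$.
\end{lem}
\begin{proof}
Divide $[0,t]$ into consecutive intervals, each of length equal to the Kepler period determined by $(z,\dot z)$ at its left end. On each interval compare $z$ with the corresponding Kepler solution. By (B1) and the scale invariance of the Kepler problem, Gronwall's inequality over one period has a constant depending only on $e_0$. So \eqref{Neweq} shows that the $k$-th derivatives of the two curves differ by $O(\ka^{0.59+k/2})$, for $k\le3$.

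We may therefore replace the loss rates by their means, with relative error $O(\ka^{0.59})$. The last incomplete period contributes $O(\ka^{7/2})$ to $E$ and $O(\ka^3)$ to $J$. Define
\[
\tilde E(t)=E(0)-\int_0^t\mathcal F_E(a,e)\,dt',\qquad\tilde J(t)=J(0)-\int_0^t\mathcal F_J(a,e)\,dt' .
\]
Proposition \ref{balance} gives $\tilde E/E=1+O(\ka^{0.09})$ and $\tilde J/J=1+O(\ka^{0.09})$.

Let $\tilde y=(\log\tilde a,\tilde e^2)$ be associated with $(\tilde E,\tilde J)$ by \eqref{elements}. The number $\tilde e^2$ may be slightly negative. This is harmless, since all formulas are smooth in $e^2<1$. Then $\tilde y$ solves \eqref{Peters}, written in the variables $(\log a,e^2)$, up to an error $O(\ka^{3.09})$. In the range allowed by (B1), the right side of that system has Lipschitz constant at most $C\ka^3\bar a^{-4}$. The lemma follows from Gronwall's inequality and \eqref{logR}.
\end{proof}
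This improves (B1).

\subsection{Proof of Theorem \ref{main}}
Fix $\sigma\in[\sigma_-,\sigma_+]$. By Propositions \ref{data} and \ref{h2}, the assumptions (B1)--(B3) hold strictly for $t_1=0$. Lemma \ref{Newton}, Propositions \ref{h2} and \ref{top}, and Lemma \ref{aver} show that they remain strict as long as (B4) holds. They bound a high Sobolev norm of the solution and keep $h$ small, so the solution can be continued. Hence one of two cases occurs:
\begin{itemize}
\item[(a)] The solution exists on $[0,T]$ and satisfies (B1)--(B4) with $t_1=T$.
\item[(b)] There is a first time $t_*\in[0,T)$ at which $B(t_*)=\pm\ka^{-1}$.
\end{itemize}

Let $\mathcal S_\pm$ be the set of $\sigma$ for which (b) holds with the sign $\pm$. In case (b), \eqref{trans} gives $\pm\dot B(t_*)>0$. By continuous dependence on the data, the disjoint sets $\mathcal S_\pm$ are therefore relatively open in $[\sigma_-,\sigma_+]$. They contain $\sigma_\pm$ respectively. Since the interval is connected, they do not cover it. So (a) holds for some $\sigma$.

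The corresponding solution satisfies \eqref{gauge} for $t\ge0$, and hence solves \eqref{EKG}. Statement (1) follows from \eqref{hdec}, \eqref{h1bd} and \eqref{low}, which give the bound $O(\ka+\ka\nu^3T^{1/2})=O(\ka^{1-3\theta})$. Statement (2) follows from \eqref{low}. Statement (3) follows from Lemma \ref{aver} and $|e-\bar e|^2\le|e^2-\bar e^2|$. By Lemma \ref{wave} and Proposition \ref{h2}, the expression in (4) is
\[
O(\ka^{2.2}\nu^6T+\ka^{3.4})=O(\ka^{2.19}).
\]
This proves Theorem \ref{main}, apart from Proposition \ref{data}.\qed

\section{Existence of Initial Data}\label{secdata}
We now prove Proposition \ref{data}. The data must satisfy the constraint equations exactly, and they must launch no fast oscillation to a very high order. We first construct a slowly varying approximate solution, and then correct its data at $t=0$.

\subsection{An approximate solution}
In this subsection $t\in[-5/\nu,1]$. We say that a quantity is $O(\delta)$ if all its derivatives $Z^k$ have norm $\les\delta$, uniformly in $t$. For components of the metric, which lie in $L^6$, the norm is $\|\pa\cdot\|_{L^2}$. For $v$ and $F$ it is $\|\Upsilon\cdot\|_{L^2}$. The iteration below loses derivatives. This does not matter, because it is stopped after a fixed number of steps.

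Fix a position and a velocity in the plane with elements $(R,e_0)$ and $J>0$. A \emph{configuration} consists of a plane curve $z$ with this position and velocity at $t=0$, and of symmetric fields $v(t,x)$, $q^{ij}(t,x)$, $u^\b(x)$, such that
\begin{equation}\label{conf}
\ddot z=O(\ka),\quad v=O(\ka),\quad q=O(\ka^2),\quad u^0=O(\ka),\quad u^i=O(\ka^{3/2}).
\end{equation}
Then $\dot z=O(\ka^{1/2})$. Let $\zeta_0$ be a smooth function of $\nu t$ which vanishes near $t=-5/\nu$ and equals $1$ for $t\ge-4/\nu$. To a configuration we associate $\phi=\Phi+v$ and
\[
h^{ij}=-16\pi\ka\Box^{-1}(\zeta_0\cT_*^{ij})+q^{ij},\qquad h^{0i}=u^i-\int_0^t\pa_jq^{ij}dt',\qquad h^{00}=u^0-\int_0^t\pa_ih^{0i}dt' .
\]
Since $\pa_j\cT_*^{ij}=0$, the gauge condition \eqref{gauge} holds exactly. By \eqref{slow1} and \eqref{conf}, $h=O(\ka)$.

Define a new configuration by
\begin{equation}\label{iter}
\begin{split}
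&q'^{ij}=\Box^{-1}\big(\zeta_0(S^{ij}+16\pi\ka\cT_*^{ij})\big),\\
&\Delta u'^0=S^{00}+\pa_i\pa_jq'^{ij},\qquad\Delta u'^i=S^{0i}-\pa_j\pa_tq'^{ij}\qquad\text{at }t=0,\\
&L_zv'-\ddot z'\cdot(\nabla Q_+-\nabla Q_-)=F-(P_1-L_z)v,\qquad(v',\nabla Q_+)=0 .
\end{split}
\end{equation}
All unprimed objects are computed from the old configuration. At each time, the last line is a self-adjoint Fredholm problem for the pair $(v',\ddot z')$. Pairing with $\nabla Q_+$ bounds $\ddot z'$, and then \eqref{ellest} bounds $v'$. So this problem is uniquely solvable, and its solution operator is bounded together with its derivatives in $z$.

We check that \eqref{conf} is preserved. By \eqref{gauge}, $\Lambda(h)$ is the sum of $\pa_\a(h^{\a\b}\pa_\b h)$ and of a term which is $O(\ka^2)$ in $L^{6/5}$. Hence $(|\nabla|+\nu)^{-1}\Lambda(h)$ is $O(\ka^2)$ in $L^2$. Again by \eqref{gauge}, every second derivative of $h^{0\b}$ is a spatial derivative of a first derivative of $h$. So $\Lambda^{0\b}(h)$ is $O(\ka^2)$ in $\dot H^{-1}$. Finally $\cT-\cT_*$ and $F$ are $O(\ka)$, and $\cT_*^{0i}$ is $O(\ka^{1/2})$. These facts and \eqref{slow1} give \eqref{conf} for the new configuration.

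Denote the difference of two configurations by square brackets. Say that their distance is $O(\delta)$ if
\[
[z]=O(\delta),\qquad[v]=O(\ka^{1-3\theta/2}\delta),\qquad[q],\ [u]=O(\ka^{2-2\theta}\delta).
\]
Then $[\dot z]=O(\nu\delta)$, and $[h]=O(\ka\delta)$ because $\nu^{-2}\ka^{2-2\theta}=\ka$. It follows that $[\cT-\cT_*]=O(\ka^{1-3\theta/2}\delta)$ and $[\Lambda]=O(\ka^2\delta)$ in the norms just used. At $t=0$ we have $[\cT_*]=0$, since $z(0)$ and $\dot z(0)$ are fixed. Therefore
\[
[q'],\ [u']=O(\ka^{2-3\theta/2}\delta).
\]
In the last line of \eqref{iter}, the largest difference is $[\dot z^i\dot z^j]=O(\ka^{1-\theta}\delta)$. Therefore
\[
[v'],\ [\ddot z']=O(\ka^{1-\theta}\delta),\qquad[z']=O(\nu^{-2}\ka^{1-\theta}\delta)=O(\ka^\theta\delta).
\]
Thus each step reduces distances by a factor $O(\ka^{\theta/2})$.

Start with $\ddot z=0$ and $v=q=u=0$. After a fixed number of steps we reach a configuration at distance $O(\ka^{N+2})$ from its image. Call its fields $(h_{\rm ap},\phi_{\rm ap})$, and let $\mathcal E=\Box h_{\rm ap}-S$. By \eqref{iter}, the error in \eqref{phieq} and the components $\mathcal E^{ij}$ are $O(\ka^{N+2})$ in $L^2$ for $t\ge-4/\nu$. At $t=0$ the components $\mathcal E^{0\b}$, with their spatial derivatives, are $O(\ka^{N+2})$ in $L^2\cap\dot H^{-1}$.

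Since \eqref{gauge} holds, $\mathcal E$ is $-2D^2$ times the contravariant error in the Einstein equations. For $t\ge-4/\nu$ the Bianchi identity therefore gives
\[
\pa_t\mathcal E^{0\b}+\pa_i\mathcal E^{i\b}=(\Gamma\cdot\mathcal E)^\b+O(\ka^{N+2}).
\]
Here $\Gamma$ is linear in $\pa h_{\rm ap}$, and the last term is measured in $L^2\cap L^{6/5}$. Integrate from $t=0$, first for $\b=i$ and then for $\b=0$. If $\mathcal E^{0\b}=O(\delta)$ in $L^2$, we obtain
\[
\mathcal E^{0\b}=O(\ka\nu^{-2}\delta+\ka^{N+1}),\qquad\ka\nu^{-2}=\ka^{2\theta}.
\]
After finitely many repetitions, $\mathcal E^{0\b}=O(\ka^{N+1})$ in $L^2$. One more integration gives $\mathcal E^{0\b}=O(\ka^N)$ in $\dot H^{-1}$.

We claim that
\begin{equation}\label{apN}
h_{\rm ap}-h_*=O(\ka\nu^{3/2})\qquad\text{for }t\ge-4/\nu .
\end{equation}
For the $ij$ components this is \eqref{slow2}. For the others,
\[
\Delta(h_{\rm ap}-h_*)^{0\b}=(S+16\pi\ka\cT_*+\mathcal E)^{0\b}+\pa_t^2h_{\rm ap}^{0\b}.
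\]
The last term equals $\pa_i\pa_jq^{ij}$ or $-\pa_j\pa_tq^{ij}$. So the right side is $O(\ka^2)$ in $\dot H^{-1}$, which bounds the spatial gradient. For the time derivative we use
\[
\pa_t(h_{\rm ap}-h_*)^{0\b}=-\pa_i(h_{\rm ap}-h_*)^{i\b}-\pa_\a h_*^{\a\b}.
\]
Here $\pa_\a h_*^{\a0}=0$. Also $\pa_\a h_*^{\a i}=-16\pi\ka\Delta^{-1}\pa_t\cT_*^{0i}$ is $O(\ka^2)$ in $L^2$, because $\pa_t\cT_*^{0i}$ is odd, rapidly decaying and of size $\ka$. This proves \eqref{apN}.

The orthogonality condition \eqref{orth} holds up to $O(\ka^N)$. Imposing it exactly changes $z$ and $v$ by $O(\ka^N)$.

\subsection{Proof of Proposition \ref{data}}
From now on $O(\cdot)$ refers to Sobolev norms of a fixed order, much larger than $N$, formed with the derivatives $\pa$. Let $|\sigma|\le C\nu^N\ka^{-1}$, and let $\mathcal Y=Y(\cdot-z(0))+Y(\cdot+z(0))$. At $t=0$ prescribe
\[
(h^{ij},\pa_th^{ij})=(h^{ij}_{\rm ap},\pa_th^{ij}_{\rm ap}),\qquad(\phi,\pa_t\phi)=(\phi_{\rm ap},\pa_t\phi_{\rm ap})+\sigma(\mathcal Y,\la\mathcal Y).
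\]

We solve the constraints by the method of Lottermoser \cite{Lott}. Express the first and second time derivatives of $h^{0\b}$ by means of \eqref{gauge}. The $0\b$ components of \eqref{heq} then become equations for $u^\b=h^{0\b}(0)$:
\[
\Delta u^0=S^{00}+\pa_i\pa_jh^{ij},\qquad\Delta u^i=S^{0i}-\pa_j\pa_th^{ij}.
\]
Near $h^{0\b}_{\rm ap}(0)$, the right sides define a map from $\{u\in L^6:\nabla u\in H^k\}$ to $\dot H^{-1}\cap H^{k-1}$ with Lipschitz constant $O(\ka)$. The contraction principle gives a symmetric solution
\[
u^\b=h_{\rm ap}^{0\b}(0)+O(\ka|\sigma|+\ka^N),
\]
which depends continuously on $\sigma$. By elliptic regularity, all derivatives of $\nabla u$ lie in $L^2$.

Set $\pa_th^{0\b}=-\pa_ih^{i\b}$ at $t=0$, and let $(h_{\rm ex},\phi_{\rm ex})$ solve \eqref{heq}, \eqref{phieq} with these data. Comparing \eqref{heq} with the equations for $u$ shows that the time derivative of \eqref{gauge} also holds at $t=0$. Hence $(h_{\rm ex},\phi_{\rm ex})$ solves \eqref{EKG}.

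Energy estimates for the difference show that this solution exists on $[-3,1]$. On this interval the scalar equation linearized at $\phi_{\rm ap}$ differs from $\pa_t^2+L_{z(0)}$ by $O(\ka^{1/2})$, and the scalar field enters \eqref{heq} with a factor $\ka$. Hence
\begin{equation}\label{exap}
h_{\rm ex}-h_{\rm ap}=O(\ka|\sigma|+\ka^N),\qquad\phi_{\rm ex}-\phi_{\rm ap}=\sigma\e^{\la t}\mathcal Y+O(\ka^{1/2}|\sigma|+\ka^N).
\end{equation}

Let $\zeta_1(t)$ vanish for $t\le-3$ and equal $1$ for $t\ge-2$. Put $k_0=(h_{\rm ex}-h_{\rm ap})(0)$, and define
\[
h=h_{\rm ap}+k_0+\zeta_1(h_{\rm ex}-h_{\rm ap}-k_0),\qquad\phi=\phi_{\rm ap}+\zeta_1(\phi_{\rm ex}-\phi_{\rm ap}).
\]
The static term $k_0$ is kept so that the function which is cut off lies in $L^2$.

On $[-3,-2]$, \eqref{exap} shows that $\fe_0,\fe_1=O(\nu^N)$ and $\fe_2=O(\nu^N\ka^{-1})$. Each $Z_0$ costs a factor $\nu^{-1}$ there. For $t\le-3$ the errors are $O(\nu^N)$ together with all the required derivatives $Z^k$, because $k_0$ is static. This proves (i). Property (ii) follows from \eqref{conf}, \eqref{apN} and \eqref{exap}.

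Finally, since $(Y,\nabla Q)=0$, the perturbation \eqref{exap} changes $z$ only by $O(\ka^{1/2}|\sigma|+\ka^N)$. On $[-1,0]$ it therefore changes $\a_+$ by $2\la\sigma\e^{\la t}+O(\ka^{1/2}|\sigma|+\ka^N)$. Hence
\[
B(0)=2\la^N(1-\e^{-\la})\,\nu^{-N}\sigma+O(\ka^{-1/2}).
\]
Choose the constant in the range of $\sigma$ large enough. Then the continuous function $\sigma\mapsto B(0)$ passes from below $-\ka^{-1}$ to above $\ka^{-1}$, and (iii) holds on a suitable subinterval.\qed

\end{document}
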